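\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bF{\mathbb F}\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title{Distance-regular and distance-biregular graphs\\ with few distinct intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

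\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a distance-regular or distance-biregular graph with minimum degree at least three. We prove that the diameter of $\Gamma$ is bounded by a function of the number of distinct columns of its intersection array, with no dependence on the valencies. This is a valency-free form of the Bannai--Ito conjecture. The proof uses the integrality of the eigenvalue multiplicities to bound certain heights, and then a reduction modulo the square of a prime.
\end{abstract}

{\it Keywords: Distance-regular graph, Distance-biregular graph, Bannai--Ito conjecture, Height}

{\it Math. Subj. Class.: 05E30, 05C50, 11G50}

\section{Introduction}\label{sec_1}

All graphs in this paper are finite, simple and connected. For a vertex $u$ of $\Gamma=(V,E)$, we write $\Gamma_i(u)$ for the set of vertices at distance $i$ from $u$. Suppose that, for every $i$, the numbers $c_i(u)$, $a_i(u)$, $b_i(u)$ of neighbours that a vertex of $\Gamma_i(u)$ has in $\Gamma_{i-1}(u)$, $\Gamma_i(u)$, $\Gamma_{i+1}(u)$ do not depend on that vertex. Then the triples $(c_i(u),a_i(u),b_i(u))$ are the {\em columns} of the {\em intersection array at} $u$. If this holds for all $u$, the graph is {\em distance-regularized}. By a theorem of Godsil and Shawe-Taylor \cite{gst}, it is then distance-regular or distance-biregular.

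Two kinds of theorems bound the diameter $d$ of such a graph when the minimum degree is at least three.

In the first kind the valencies are arbitrary, but the array has a prescribed shape. Feit and Higman \cite{fh} treated generalized polygons, and Bannai and Ito \cite{bi73} and Damerell \cite{dam} treated Moore graphs. Moore geometries and their generalizations followed; see \cite[Section 6.8]{bcn} and \cite{fug}. For girth $2d-2$, Cioab\u a, Koolen and Nozaki \cite{ckn} bounded the diameter of bipartite distance-regular graphs, and Argenti and Siciliano \cite{as} proved $d\le 50$ for unbalanced distance-biregular graphs. In all these cases the array repeats its initial column, or pair of columns, until the last few positions.

In the second kind the array is arbitrary, but the valency is fixed. Bannai and Ito \cite[p.~237]{bi84} conjectured that there are finitely many distance-regular graphs of each valency $k\ge3$. This was proved by Bang, Dubickas, Koolen and Moulton \cite{bdkm}, building on \cite{bkm}. The constants in that proof depend on $k$.

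In both situations the array has a bounded number of distinct columns. We show that this alone bounds the diameter.

\begin{maintheorem*}
For every positive integer $r$ there is a constant $C_r$ with the following property. Let $\Gamma$ be a distance-regularized graph with minimum degree at least three and diameter $d$. Suppose that, after deleting $e$ columns from the intersection array at some vertex, at most $r$ distinct columns remain. Then
\[
d\le C_r(e+1).
\]
\end{maintheorem*}

Taking $e=0$, the diameter is bounded in terms of the number of distinct intersection numbers, however large these numbers are. An array of valency $k$ has at most $2k$ distinct columns, so we obtain a new proof of the Bannai--Ito conjecture. We also recover the finiteness statements in the theorems of the first kind, but not their numerical values: we argue by contradiction and do not compute $C_r$. The hypothesis on the degree is needed because of the polygons, and the dependence on $r$ because of the hypercubes.

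The paper is organized as follows. Section \ref{sec_2} collects the results we quote and proves a lemma on arrays with a long tail. In Section \ref{sec_3} we take a sequence of counterexamples and write the minimal polynomial as an exponential polynomial, with one exponential for each long run of equal columns. Section \ref{sec_4} shows that, at every place of $\bQ$, two coprime exponential polynomials have few approximate common zeros near the eigenvalues. In Section \ref{sec_5} we combine this with the integrality of the multiplicities to exclude all long runs except the head and the tail. These are excluded in Section \ref{sec_6}. Section \ref{sec_7} completes the proof and gives some consequences.

Several of our tools have earlier sources. Section \ref{sec_4} adapts to all places the Wronskian method of Corvaja and Zannier \cite{cz} for greatest common divisors over function fields (see also \cite{gsw}), together with Steinmetz's device for moving coefficients \cite{ste}. Section \ref{sec_5} uses the argument of the Kolchin--Ostrowski theorem \cite{kol}. Reducing the eigenvalue equation modulo a prime is the approach of \cite{fug,ckn,as}; our version uses a $p$-derivation in the sense of \cite{bui}.

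\section{Preliminaries and first results}\label{sec_2}

Until Section \ref{sec_7}, $\Gamma$ is distance-regular with valency $k\ge3$ and diameter $d$. We refer to \cite{bcn,dkt} for the standard facts, and we put $q=b_1$ and $s=a_1+1$.

The $c_i$ are non-decreasing and the $b_i$ are non-increasing, so equal columns are consecutive. A {\em run} is a maximal set of equal columns among the columns $1,\dots,d-1$. The {\em band} of a run with column $(c,a,b)$ is the pair $(a,bc)$. Since $b+c=k-a$, two distinct runs with the same band have columns $(c,a,b)$ and $(b,a,c)$.

The first run is the {\em head}, of length $h$. The only other run that can share its band is the {\em tail}, with column $(q,a_1,1)$ and length $t\ge0$. The tail occupies the columns $d-t,\dots,d-1$, and $t\le h$ \cite[Section 2.3]{bdkm}.

\begin{theorem}[Ivanov \cite{iva}; see {\cite[Section 5.9]{bcn}}]\label{th_iva}
A run which starts at column $i\ge2$ has length at most $i+1$.
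\end{theorem}

If $h\ge2$, then $c_2=1$ and every edge lies in a unique maximal clique. These cliques have $s+1$ vertices and are called {\em lines}. In this case $q=k-s$ is a positive multiple of $s$, so $q\ge\max\{2,s,k/2\}$.

Define
\[
T_i=\begin{pmatrix}x-a_i&-b_{i-1}c_i\\1&0\end{pmatrix},\qquad
\binom{P}{P_d}=T_d\cdots T_1\binom{x}{1},\qquad
Q=(1,0)\,T_d\cdots T_1\binom10 .
\]
Then $P$ is the minimal polynomial of $\Gamma$, it has $d+1$ simple zeros, and the multiplicity of an eigenvalue $\theta$ satisfies
\begin{equation}\label{eq_mult}
\frac{\mult(\theta)}{|V|}=\frac{Q(\theta)}{P'(\theta)}.
\end{equation}
Taking determinants gives $P_d(\theta)Q(\theta)=\prod_{i=1}^d b_{i-1}c_i$. Hence
\[
\mult(\theta)\,P_d(\theta)\,P'(\theta)=\mathfrak m,\qquad\text{where }\ \mathfrak m=|V|\prod_{i=1}^d b_{i-1}c_i .
\]
Thus $P'(\theta)$ divides $\mathfrak m$ in the ring of algebraic integers, and $|P'(\theta)|\ge(2k)^{-d}$.

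For every place $v$ of $\bQ$ we fix an embedding $\overline\bQ\subset\bC_v$. Put $\mu_p=-\log|\mathfrak m|_p$ and $\mu_\infty=d\log k$. Then
\begin{equation}\label{eq_mu}
-\log|P'(\theta)|_v\le2\mu_v\quad\text{for all }v,\qquad \sum_v\mu_v=O(d\log k).
\end{equation}

We need two results from number theory. We write $\hgt$ for the absolute logarithmic Weil height.

\begin{theorem}[Zhang \cite{zha}]\label{th_zha}
Let an irreducible curve in $(\overline\bQ^{\,*})^2$ be given which is not a translate of a subtorus. For some $\gamma>0$, only finitely many of its points $(z,z')$ satisfy $\hgt(z)+\hgt(z')<\gamma$.
\end{theorem}

\begin{theorem}[\cite{dr,dp}; see {\cite[Section 4]{bb}}]\label{th_dr}
Let $F\in\bC_p[\tau][w]$ be monic of degree $N$ in $w$, and suppose that its discriminant has no zero with $|\tau|<\sigma$. Then every root of $F$ in $\bC_p[[\tau]]$ converges for $|\tau|<\sigma/c$, where $c=1$ if $p>N$, and $c=Np^{1/(p-1)}$ otherwise.
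\end{theorem}

The conclusion also holds if the coefficients of $F$ are analytic and bounded by $1$ on $|\tau|\le\sigma$, and the discriminant has no zero there. Indeed, the theorem applies to all sufficiently long truncations of $F$, whose roots are bounded by $1$ and converge coefficientwise to those of $F$.

The next lemma deals with a tail almost as long as the head. It is in the spirit of \cite{ah}.

\begin{lemma}\label{lem_tail}
Suppose that $t\ge2$ and $3t\ge d$. Then there is a distance-regular graph with valency at least three and diameter $d'\ge\lfloor d/2\rfloor$ whose head has length at least $d'-(d-2t+1)$.
\end{lemma}
\begin{proof}
Call $i$ {\em far} if $d-t\le i\le d-1$. If $\dist(u,y)=i$ is far, then $y$ has a unique neighbour $y^u$ in $\Gamma_{i+1}(u)$. The other $s-1=a_i$ vertices of the line $yy^u$ lie in $\Gamma_i(u)$, so the remaining $q$ neighbours of $y$ lie in $\Gamma_{i-1}(u)$. We call $yy^u$ the {\em rising line} of $y$ with respect to $u$. The triangle inequality gives:
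\begin{itemize}
\item[(F)] if $y_1\sim y$, and $\dist(u,y)$ and $\dist(u,y_1)=\dist(u,y)-1$ are far, then $u^{y_1}=u^y$.
\end{itemize}
Since $c_d\ge q$, the components of $\Gamma_d(u)$ are either all single vertices or all lines. Iterating $y\mapsto y^u$ leads from any vertex at distance at least $d-t$ from $u$ to one of these components, and adjacent vertices lead to the same one. Hence vertices in different components are at distance greater than $2t$.

{\em Case 1: the components are vertices.} Suppose that $\Gamma$ is not antipodal. Choose $u$ and distinct $y,w\in\Gamma_d(u)$ with $i=\dist(y,w)$ minimal, so that $2t<i<d$. The map $u'\mapsto y^{u'}$ is a bijection $\Gamma_1(u)\to\Gamma_1(y)$, and likewise for $w$. As $q\ge2$, we can choose $u'$ with $\dist(y^{u'},w)=i-1$ and $w^{u'}\ne w^y$. By (F), the vertices $y^{u'},w^{u'}\in\Gamma_d(u')$ are at distance $i-1$ or $i-2$, a contradiction.

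So $\Gamma$ is antipodal. Its folded graph has valency $k$, diameter $d'=\lfloor d/2\rfloor$ and the same columns $1,\dots,d'-1$ \cite[Proposition 4.2.2]{bcn}, as required.

{\em Case 2: the components are lines.} Let $\ell\subseteq\Gamma_d(u)$ be a line. For $u'\sim u$, either one or all vertices of $\ell$ lie in $\Gamma_d(u')$. For $y\in\ell$, let $\ell_y$ be the line through $u$ contained in $\Gamma_d(y)$. These lines cover $\Gamma_1(u)$, and if two of them coincide then all do. Therefore
\begin{itemize}
\item[(B)] $y\mapsto\ell_y$ is a bijection from $\ell$ to the set of lines through $u$.
\end{itemize}
Thus $k=s(s+1)$ and $s\ge2$, and each $u'\sim u$ is at distance $d$ from exactly one vertex of $\ell$.

Suppose that some $\Gamma_d(u)$ contains two lines $\ell,\ell'$. Make all choices, including $y\in\ell$ and $w\in\ell'$, so that $i=\dist(y,w)$ is minimal. By the preceding paragraph, $i<d$. By minimality, $\ell$ is the rising line of $y$ with respect to $w$, and $\ell'$ is that of $w$ with respect to $y$. So there are $s$ choices of $y\in\ell$ for the given $w$.

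All these choices give the same vertex $w^y$. If $i<d-1$, this follows from (F), applied to the vertex $y^w$. If $i=d-1$, apply (B) to $y^w$ and the line through $w$ in $\Gamma_d(y^w)$. It gives a neighbour of $w$ at distance $d$ from all of $\ell$.

By (B) we can therefore choose $y$, and $u'\in\ell_y\setminus\{u\}$, so that the vertex $w'$ of $\ell'\cap\Gamma_d(u')$ is not $w^y$. The line of $\Gamma_d(u')$ through $y$ is not $\ell$, so it contains a vertex $y_1$ with $\dist(y_1,w)=i-1$. By (F), $y_1$ and $w'$ are at distance $i-1$ or $i-2$. This contradicts minimality.

Hence $\Gamma_d(u)$ is a single line. The distance matrices then satisfy $A_d^2=(s+1)I+A_1$, so $A_d$ generates the adjacency algebra. Moreover $A_dA_j$ is a combination of $A_{d-j}$ and $A_{d-j+1}$. It follows that the distance-$d$ graph is distance-regular of valency $s+1\ge3$, with distance matrices $A_0,A_d,A_1,A_{d-1},\dots$ in this order. It has $kq^{t-1}=(s+1)s^{2t-1}$ vertices at distance $2t$ from a given one, so its head has length at least $2t-1$.
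\end{proof}

\section{The minimal polynomial of a graph with few long runs}\label{sec_3}

Assume that the Main Theorem fails for distance-regular graphs. Then there is a sequence of such graphs, with $k\ge3$ and $d\to\infty$, in which a bounded number of runs contain all but $o(d)$ columns. The valency may vary arbitrarily along the sequence. We work with this sequence until the end of Section \ref{sec_6}.

Fix a non-principal ultrafilter on the index set. Limits are taken along the ultrafilter, statements are understood to hold on a set of indices belonging to it, and the index is suppressed. The letters $\gamma$ and $C$ denote positive constants independent of the index.

A run is {\em long} if its length is not $o(d)$. We number the long runs $1,\dots,r$ in their natural order. By Theorem \ref{th_iva}, the first one is the head.

If run $i$ has column $(c,a,b)$, let $\lambda_i,\bar\lambda_i\in\bQ((1/x))$ be the roots of $\lambda^2-(x-a)\lambda+bc$, with $\lambda_i\sim x$, and put $z_i=\lambda_i/\bar\lambda_i$. Distinct bands give distinct quadratic extensions of $\bQ(x)$. Let $\cC$ be the smooth projective curve with function field $\bQ(x,\lambda_1,\dots,\lambda_r)$. Its degree over the $x$-line is at most $2^r$, and the $\lambda_i$ have zeros and poles only above $x=\infty$.

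We use two fields of sequences of functions on $\cC$, both closed under $'=d/dx$.
\begin{itemize}
\item $\cD$ consists of the functions of degree $o(d)$.
\item $\cK\subset\cD$ is generated by the $\lambda_i$ and by the polynomials in $\bZ[x]$ of degree $o(d)$ with coefficients bounded by $\exp(o(d\log k))$.
\end{itemize}

Put $\ell_1=h$, and for $i>1$ let $\ell_i+1$ be the length of run $i$. Then run $i>1$ contributes $\ell_i$ equal matrices to the product $T_d\cdots T_1$. The head contributes $h$ equal matrices once we replace $\binom x1$ by $\binom{x}{k/q}$. The repeated matrix of run $i$ is conjugated to $\diag(\lambda_i,\bar\lambda_i)$ by
$\left(\begin{smallmatrix}1&-\bar\lambda_i\\1&-\lambda_i\end{smallmatrix}\right)$. With $E_i=z_i^{\ell_i}$, we obtain $P=\cP\prod_i\bar\lambda_i^{\ell_i}$, where
\begin{equation}\label{eq_P}
\cP=R\,\diag(E_r,1)\,K_{r-1}\cdots K_1\,\diag(E_1,1)\,L .
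\end{equation}
Here $K_i\in GL_2(\cK)$, the row $R=(R_+,R_-)$ has entries in $\cK$, and
\[
L=\binom{L_+}{L_-}=\binom{x-k/\lambda_1}{x-k/\bar\lambda_1}.
\]
Likewise $Q=\cQ\prod_i\bar\lambda_i^{\ell_i}$, where $\cQ$ is obtained from \eqref{eq_P} by replacing $L$ with $\binom11$.

\begin{lemma}\label{lem_entries}
All entries of $R$, $L$ and the $K_i$ are non-zero.
\end{lemma}
\begin{proof}
The first entries of $R$ and $L$ and the upper left entries of the $K_i$ are non-zero. Otherwise every term in the expansion of $P$ would contain some $\bar\lambda_i^{\ell_i}$, and $P$ would have degree at most $d-\gamma d$.

An automorphism exchanging $\lambda_i$ and $\bar\lambda_i$ exchanges the two coordinates attached to run $i$. This settles $R$ and $L$, and also $K_i$ when runs $i$ and $i+1$ have different bands.

If they have the same band, it remains to show that $K_i$ is not diagonal. Their columns are $(c,a,b)$ and $(b,a,c)$ with $b\ne c$. At $x=k$, the vector $T_j\cdots T_1\binom x1$ is proportional to $\binom{b_j}{1}$. It is an eigenvector with eigenvalue $b$ in the first run and $c$ in the second. So $K_i$ sends one coordinate axis to the other at a point above $x=k$.
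\end{proof}

We now choose independent exponentials $X_1,\dots,X_n$. If two long runs $i<i'$ have the same band and $\ell_i/\ell_{i'}\to\alpha/\beta$, with $\alpha,\beta$ coprime positive integers, they share one exponential $X_j=z_i^{\lfloor\ell_i/\alpha\rfloor}$. Then $E_i/X_j^{\alpha}$ and $E_{i'}/X_j^{\beta}$ are powers of $z_i$ lying in $\cK$. Every other long run $i$ has its own exponential $X_j=E_i$.

We write $m_j$ for the exponent in $X_j$, so that $m_j\ge\gamma d$, and we let $X_1$ belong to the head. Thus $X_1$ occurs only in $E_1$ and possibly in $E_r$. The ring $\cK[X^{\pm}]$ generated by $\cK$ and the $X_j^{\pm1}$ contains $\cP$ and $\cQ$, and it is closed under $d/dx$.

\begin{lemma}\label{lem_indep}
\begin{enumerate}
\item The functions $X_1,\dots,X_n$ are algebraically independent over $\cD$.
\item An element $G\in\cD[X^\pm]$ with at least two terms has at least $\gamma d$ distinct zeros with $x\ne\infty$.
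\item The Laurent polynomials $\cP$ and $\cP'$ are coprime.
\end{enumerate}
\end{lemma}
\begin{proof}
The points above $x=\infty$ correspond to the elements of the Galois group of $\cC$ over the $x$-line. The order of $z_i$ at these points is $-2\chi_i$, where $\chi_i$ is the quadratic character of its band. Distinct characters are linearly independent. By the choice of the $X_j$, each monomial $X^u$ with $u\ne0$ therefore has degree at least $\gamma d$, where $\gamma$ depends on $u$.

Take a shortest linear relation among monomials over $\cD$, divide it by one of its terms, and differentiate. We find that the ratio of two of its terms is constant, which is impossible. This proves 1.

If 2 fails, then $G'/G\in\cD$. By 1, all terms of $G$ then have the same logarithmic derivative, which is again impossible. Finally, a common factor of $\cP$ and $\cP'$ would, by 2, give multiple zeros of $P$.
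\end{proof}

\section{The common zeros of two exponential polynomials}\label{sec_4}

A {\em node} is a point of $\cC(\overline\bQ)$ whose $x$-coordinate is an eigenvalue of $\Gamma$. We use the same letter $\theta$ for both. The set of nodes is Galois-stable and has $O(d)$ elements. When finitely many non-zero elements of $\cK$ are under discussion, we discard the $o(d)$ nodes at which they have a zero or a pole.

A non-negative function $\eta=\eta_v(\theta)$ of a place and a node is {\em negligible} if
\[
\sum_v\sum_\theta\eta_v(\theta)=o(d^2\log k).
\]
Sums and constant multiples of negligible functions are negligible. So is a constant at one fixed place, and so is $\log(d\log k)$ at $v=\infty$. We write $|\cdot|$ for $|\cdot|_v$.

If $f\in\cK^*$, then $\bigl|\log|f(\theta)|\bigr|$ is negligible. Indeed, $f(\theta)$ is a quotient of algebraic integers whose conjugates are bounded by $\exp(o(d\log k))$, and the product formula applies.

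Next, let $f\in\cK^*$ or $f=X^u$. There is a negligible $\eta$ such that $x$ is a coordinate on a disc $|x-\theta|<\exp(-\eta)$ about each node, $f$ is analytic on this disc, and
\begin{equation}\label{eq_an}
|f(x)/f(\theta)-1|\le\exp(\eta)\,|x-\theta|.
\end{equation}
For the polynomials generating $\cK$ this is Taylor's formula. It passes to square roots, sums and quotients. It passes to $X^u$ after adding $O(\log d)$ to $\eta_\infty$.

For $F\in\cK[X^\pm]$ and $y\in(\bC_v^*)^n$, let $F_y$ be the function obtained from $F$ by replacing each $X_j$ with $y_jX_j$. Note that $(F_y)'=(F')_y$. We put $|y-1|=\max_j|y_j-1|$.

\begin{lemma}\label{lem_rouche}
Let $F\in\cK[X^\pm]$ have $N\ge1$ terms, and let $\eta_0$ be negligible. There are a negligible $\eta$ and radii $\rho=\rho_v(\theta)$, with $\exp(-\eta)\le\rho\le\exp(-\eta_0)$, such that the following holds. If $|y-1|<\exp(-\eta)$, then $F_y$ and $F$ have the same number of zeros in $|x-\theta|<\rho$, and this number is less than $N$.
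\end{lemma}
\begin{proof}
Divide $F$ by the value $X^u(\theta)$ of largest absolute value among its monomials, and let $\sum f_i(x-\theta)^i$ be the resulting Taylor series. By \eqref{eq_an}, $|f_i|\le\exp((i+1)\eta_1)$ for a negligible $\eta_1$. For $y$ near $1$, the coefficients of $F_y-F$, normalized in the same way, satisfy this bound multiplied by $|y-1|$.

The Wronskian of the terms of $F$ is non-zero. Hence each monomial of $F$ is a $\cK$-linear combination of $F,F',\dots,F^{(N-1)}$. After enlarging $\eta_1$, it follows that $|f_i|\ge\exp(-\eta_1)$ for some $i<N$.

At a finite place take $\rho=\exp(-\eta_0-(N+2)\eta_1)$. The number of zeros is the least $i$ for which $|f_i|\rho^i$ is maximal. This index is less than $N$, and it does not change when $|y-1|<\exp(-2\eta_1)\rho^{N-1}$.

At $v=\infty$, decrease this $\rho$ by a bounded factor so that one term $|f_i|\rho^i$, with $i<N$, exceeds twice the sum of all the others. Then apply Rouch\'e's theorem.
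\end{proof}

\begin{proposition}\label{prop_gcd}
Let $n\ge2$, let $A,B\in\cK[X^\pm]$ be coprime, and let $\varepsilon>0$. There is a negligible $\eta$ such that, at each place $v$, at most $\varepsilon d$ nodes $\theta$ have the following property: for some $y$ with $|y-1|<\exp(-\eta)$, the functions $A_y$ and $B_y$ have a common zero in $|x-\theta|<\exp(-\eta)$.
\end{proposition}
\begin{proof}
Call such nodes {\em bad}. We may assume that $A$ and $B$ are coprime polynomials. Let $M$ be a large fixed integer; the $O$-constants below do not depend on it.

Consider the elements of the ideal $(A,B)$ whose exponents lie in the box $\{0,\dots,M-1\}^n$. The ideal defines a variety of dimension at most $n-2$. So these elements form a $\cK$-space with a basis $g_1,\dots,g_J$, where $J=M^n-O(M^{n-2})$.

Let $W_i$ be the $\bQ$-span of the products of at most $i$ coefficients of the $g_j$. Its dimension grows at most polynomially in $i$, so we can fix $i$ with $\dim W_{i+1}\le(1+M^{-2})\dim W_i$. The $\bQ$-spaces of functions
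\[
U_1=\bigoplus_j W_i\,g_j\ \subseteq\ U_2=\bigoplus_{u\text{ in the box}}W_{i+1}X^u
\]
have dimensions $N_1\le N_2$ with $N_2-N_1=O(N_1/M^2)$. The sums are direct by Lemma \ref{lem_indep}.

Let $\Omega\in\cK[X^\pm]$ be the Wronskian of a basis of $U_1$ made of products of the above kind. It is non-zero. By the Cauchy--Binet formula, $\Omega$ is a $\bQ$-linear combination of Wronskians of $N_1$ among the $N_2$ basis elements $fX^u$ of $U_2$. Each of these Wronskians is an element of $\cK$ times the product of the corresponding monomials. Hence, after division by a single monomial, all exponents in $\Omega$ are $O((N_2-N_1)M)$. Counting poles, we see that $\Omega$ has at most
\begin{equation}\label{eq_zeros}
O(N_1d/M)+o(d)
\end{equation}
zeros with $x\ne\infty$.

Lemma \ref{lem_rouche}, applied to $\cP$, gives a negligible $\eta_0$ such that at most $2^r$ eigenvalues lie in the open disc about $\theta$ of radius $\exp(-\eta_0)$, or of twice this radius if $v=\infty$. Enlarge $\eta_0$ so that the coefficients used to express the basis of $U_1$ in terms of $A$ and $B$ are analytic on these discs. Now apply Lemma \ref{lem_rouche} to $\Omega$ and $\eta_0$, obtaining $\eta$ and $\rho$.

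Let $\theta$ be bad. A common zero of $A_y$ and $B_y$ is a zero of $g_y$ for every $g$ in the basis of $U_1$. It is therefore a zero of order at least $N_1$ of their Wronskian $\Omega_y$. So $\Omega$ has at least $N_1$ zeros in the disc $|x-\theta|<\rho$.

A point of $\cC$ lies in at most $4^r$ of these discs: consider the largest disc containing it, and use the choice of $\eta_0$. By \eqref{eq_zeros}, there are $O(d/M)+o(d)$ bad nodes. It suffices to take $M$ large.
\end{proof}

\section{The multiplicities in the case of two bands}\label{sec_5}

In this section we prove the following result.

\begin{proposition}\label{prop_two}
All long runs have the same band as the head.
\end{proposition}

Assume the contrary, so that $n\ge2$. By Lemma \ref{lem_entries}, $\cP$ has an irreducible factor $G\in\cK[X^\pm]$ which {\em involves} $X_1$, meaning that it has terms of different degrees in $X_1$. Let $\cN$ be the Galois-stable set of nodes at which $G$ vanishes. By Lemma \ref{lem_indep}, $|\cN|\ge\gamma d$ and $G\nmid\cP'$.

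Let $\cL$ be the fraction field of $\cK[X^\pm]/(G)$. By Proposition \ref{prop_gcd} with $y=1$, a non-zero element of $\cL$ has a finite non-zero value at all but $o(d)$ nodes of $\cN$. We call $f\in\cL$ {\em light} if, after discarding $o(d)$ nodes,
\[
\sum_{\theta\in\cN}\hgt(f(\theta))=\sum_v\sum_{\theta\in\cN}\log^+|f(\theta)|_v=o(d^2\log k).
\]
By the usual inequalities for heights, the light elements form a subfield which contains $\cK$ and is algebraically closed in $\cL$.

\begin{lemma}\label{lem_heavy}
Some $X_j$ is not light.
\end{lemma}
\begin{proof}
Let run $i$ have column $(c,a,b)$ and a band different from that of the head. If all $X_j$ are light, then $\hgt(z_1)+\hgt(z_i)=o(\log k)$ at $\gamma d$ nodes, because $m_j\ge\gamma d$.

If $k$ is bounded, the curve traced by $(z_1,z_i)$ is fixed. It is not a translate of a subtorus, since $\chi_1\ne\chi_i$. This contradicts Theorem \ref{th_zha}.

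Let $k\to\infty$. At these nodes, the numbers $w_1=(\theta-a_1)/\sqrt q$ and $w=(\theta-a)/\sqrt{bc}$ have height $o(\log k)$, since $w_1^2=z_1+z_1^{-1}+2$ and $w^2=z_i+z_i^{-1}+2$. They satisfy
\[
w_1=\sqrt{bc/q}\;w+(a-a_1)/\sqrt q .
\]
Using two distinct eigenvalues, we deduce that the rationals $bc/q$ and $(a-a_1)^2/q$ have numerators and denominators bounded by $q^{o(1)}$.

Now $b+c=q+1-(a-a_1)$, so $\min\{b,c\}=q^{o(1)}$. The rational $\max\{b,c\}/q$ then has denominator $q^{o(1)}$ and lies within $q^{-1/2+o(1)}$ of $1$, so it equals $1$. Consequently $|a-a_1|\le q^{o(1)}$, and the bound on the denominator of $(a-a_1)^2/q$ forces $a=a_1$. Thus $\{b,c\}=\{q,1\}$, a contradiction.
\end{proof}

The derivations $\partial_j=X_j\,\partial/\partial X_j$ commute with each other and with $d/dx$. The derivations
\[
D_j=\partial_j-\frac{\partial_j\cP}{\cP'}\,\frac{d}{dx}\qquad(j=1,\dots,n)
\]
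annihilate $\cP$, and so they induce commuting derivations of $\cL$. At a node, $D_j$ is the derivative $y_j\,\partial/\partial y_j$ at $y=1$ along the zero $x(y)$ of $\cP_y$ with $x(1)=\theta$. The next lemma is where the integrality of the multiplicities is used.

\begin{lemma}\label{lem_light}
The elements $D_jx$ and $D_j\cP'/\cP'$, and all their iterated derivatives under $D_1,\dots,D_n$, are light.
\end{lemma}
\begin{proof}
By polarization, it suffices to treat $f=D^Nx$ and $f=D^N\log\cP'$, where $D=\sum u_jD_j$ with $u\in\bZ^n$, and $N\ge1$.

Such an $f$ is an element of $\cK[X^\pm]$ divided by a power of $\cP'$. At a node, $\lambda_i$ and $\bar\lambda_i$ are algebraic integers with conjugates bounded by $3k$, and $(\lambda_i\bar\lambda_i)^{\ell_i}$ divides $\mathfrak m$. Together with \eqref{eq_mu}, this gives
\begin{equation}\label{eq_crude}
\log^+|f(\theta)|_v\le\eta_v(\theta)+C\mu_v,
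\end{equation}
where $\eta$ is negligible, and $\eta$ and $C$ depend only on $f$.

Fix $\varepsilon>0$ and apply Proposition \ref{prop_gcd} to $\cP$ and $\cP'$. Let $\theta$ be a node which is not bad at $v$, and put $y_j=(1+\tau)^{u_j}$. By Lemma \ref{lem_rouche}, there are a radius $\rho\le1$ and a negligible $\eta_1$ such that, for $|\tau|<\exp(-\eta_1)$, the zeros of $\cP_y$ in $|x-\theta|<\rho$ are simple and their number is a constant less than $2^r$.

It follows that the zero $x(\tau)$ with $x(0)=\theta$ is analytic on a disc $|\tau|<\exp(-\eta_2)$, where $\eta_2$ is negligible. At $v=\infty$ this is the monodromy theorem. At a finite place, apply Weierstrass preparation on slightly smaller closed discs, and then Theorem \ref{th_dr}. The constant in that theorem differs from $1$ only at the primes $p\le2^r$.

Since $|x(\tau)-\theta|\le1$, Cauchy's estimates bound $\log^+|D^Nx(\theta)|$ by a negligible function.

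The function $g(\tau)=\cP'_y(x(\tau))$ has no zeros on the disc. At a finite place this implies $|g(\tau)/g(0)-1|<1$. At $v=\infty$ we have $\log|g(\tau)/g(0)|\le\eta_3+Cd\log k$ with $\eta_3$ negligible, by \eqref{eq_mu} and \eqref{eq_an}, and we apply the Borel--Carath\'eodory inequality. In both cases $\log^+|D^N\log\cP'(\theta)|$ is bounded by a negligible function.

At the bad nodes, and at the $o(d)$ nodes discarded in this argument, we use \eqref{eq_crude}. By \eqref{eq_mu},
\[
\sum_v\sum_{\theta\in\cN}\log^+|f(\theta)|_v\le o(d^2\log k)+O(\varepsilon d^2\log k),
\]
where the $O$-constant does not depend on $\varepsilon$. As $\varepsilon$ is arbitrary, $f$ is light.
\end{proof}

\begin{lemma}\label{lem_grading}
There is a non-trivial grading of $\cK[X^\pm]$, given by assigning integer degrees to the $X_j$, such that $G$ divides every homogeneous component of $\cP$, and all homogeneous components of $\cP'$ with at most one exception.
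\end{lemma}
\begin{proof}
Let $\cF$ be the algebraic closure in $\cL$ of the field generated by $\cK$ and the elements of Lemma \ref{lem_light}. It consists of light elements. It is stable under the $D_j$, because $D_jf=f'D_jx$ for $f\in\cK$.

Every $\cK$-derivation of $\cL$ has the form $\sum t_j\partial_j$ with $\sum t_j\partial_j\cP=0$, and so it equals $\sum t_jD_j$. Hence an element killed by all $D_j$ is algebraic over $\cK$, and it lies in $\cF$.

Call $f\in\cL^*$ {\em exponential} if $D_jf/f\in\cF$ for all $j$. The element $\cP'$ is exponential. So is every monomial, since
\[
D_jX_i/X_i=\delta_{ij}+(X_i'/X_i)\,D_jx,\qquad X_i'/X_i\in\cK .
\]
Exponential elements in distinct classes modulo $\cF^*$ are linearly independent over $\cF$. Indeed, divide a shortest relation by one of its terms and apply the $D_j$: the ratio of any two terms is killed by all $D_j$.

The lattice $\{u\in\bZ^n:X^u\in\cF\}$ is saturated, and it is proper by Lemma \ref{lem_heavy}. Take the grading given by a non-zero integer vector orthogonal to this lattice. Monomials of different degrees then lie in different classes modulo $\cF^*$. Since $\cP=0$ in $\cL$, each of its components vanishes in $\cL$. Since $\cP'$ lies in a single class, at most one of its components is non-zero in $\cL$.
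\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_two}]
Use the grading of Lemma \ref{lem_grading}, and let $\cP^+$ and $\cP^-$ be the components of $\cP$ of highest and lowest degree. They are obtained from \eqref{eq_P} by replacing $\diag(E_i,1)$ with $\diag(E_i,0)$ or $\diag(0,1)$ whenever $\deg E_i\ne0$, with opposite choices for $\cP^+$ and $\cP^-$. By Lemma \ref{lem_entries}, these expressions are non-zero. Their degrees differ, and $G$ divides both.

If $\deg X_1\ne0$, then $\cP^+$ does not involve $X_1$, whereas $G$ does. So $\deg X_1=0$. Let $i$ and $i'$ be the first and last runs with $\deg E_i\ne0$ and $\deg E_{i'}\ne0$. Then
\[
\cP^\pm=R^\pm\,H^\pm\,L^\pm .
\]
Here $L^+$ and $L^-$ are the two entries of the column standing to the right of $\diag(E_i,1)$ in \eqref{eq_P}. Similarly, $R^+$ and $R^-$ are the two entries of the row standing to the left of $\diag(E_{i'},1)$. The factors $H^\pm$ do not involve $X_1$.

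All square matrices in \eqref{eq_P} are invertible over $\cK[X^\pm]$. So $G$ divides at most one of $L^+,L^-$, and at most one of $R^+,R^-$. It follows that $G$ divides exactly one of $L^+,R^+$, and exactly one of $L^-,R^-$.

Each of these four polynomials has the form $AX_1^\alpha+B$, with $A$ and $B$ free of $X_1$. Differentiating in $X_1$ shows that it is not divisible by $G^2$. Thus $G$ is a simple factor of both $\cP^+$ and $\cP^-$.

Finally, $G\nmid G'$ because $G\nmid\cP'$. So $G$ divides neither $(\cP^+)'$ nor $(\cP^-)'$. These are two different homogeneous components of $\cP'$, contrary to Lemma \ref{lem_grading}.
\end{proof}

\section{The multiplicities in the case of one band}\label{sec_6}

By Proposition \ref{prop_two}, the long runs are the head and possibly the tail. If $t/h\to1$, then $d-2t=o(d)$, and Lemma \ref{lem_tail} gives a new sequence in which only the head is long. So we may assume that we are in one of the following cases:
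\begin{itemize}
\item[(a)] $r=n=1$;
\item[(b)] $r=n=2$, and the limit of $h/t$ is irrational;
\item[(c)] $r=2$, $n=1$, and $h/t\to\alpha/\beta$ with coprime $\alpha>\beta\ge1$.
\end{itemize}
Write $\lambda=\lambda_1$ and $z=z_1=\lambda^2/q$. The function field of $\cC$ is $\bQ(\lambda)$, and $X_j=z^{m_j}$. The limits $\rho_j=\lim m_j/d$ are linearly independent over $\bQ$.

\begin{lemma}\label{lem_coprime}
For every rational $w$, possibly depending on the index, $\cP$ and $\cQ-w\cP'$ are coprime over $\cD$.
\end{lemma}
\begin{proof}
We work at the point where $x=k$, $\lambda=q$ and $\bar\lambda=1$, and write $\ord$ for the order in $x-k$. At this point $\bar\lambda'=1/(1-q)$. Hence $L_+\ne0$, while $L_-$ has a simple zero with $L_-'=-(s+1)/(q-1)$. So
\[
\omega=1/L_+-1/L_-
\]
has a simple pole with residue $(q-1)/(s+1)\ge1/3$.

In cases (a) and (b), $\cP$ is irreducible; in case (b) this is because $\det K_1\ne0$. If the lemma fails, then $\cQ-w\cP'=f\cP$ with $f\in\cD$. By \eqref{eq_mult}, all but $o(d)$ eigenvalues have multiplicity $w|V|$, so $0<w\le2/d$. Let $Y$ be the ratio of the highest term of $\cP$ to its constant term. Comparing these two terms in $\cQ-w\cP'=f\cP$ gives $\omega=wY'/Y$. But $Y$ is a power of $z$ times an element of $\cK$, so $Y'/Y$ has residue $o(d)$. This is a contradiction.

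In case (c), the entries $R_+$ and $R_-$ are unit multiples of $(x-a_d)\lambda-c_d$ and $(x-a_d)\bar\lambda-c_d$. As $c_d\ge q$, we have $\ord R_+=0$ and $\ord R_-=1$. The matrix
$K_1=\left(\begin{smallmatrix}\kappa_1&\kappa_2\\\kappa_3&\kappa_4\end{smallmatrix}\right)$
is regular and invertible at our point. Since $P(k)=0$, the entry $\kappa_1$ vanishes there, and so $\kappa_2$ does not.

Suppose that the two polynomials have a common root $X\ne0$. For a fixed index, we regard $X$ as a Puiseux series in $x-k$, of order $\nu$, and substitute it for $X_1$. Put $\xi_1=E_1L_+/L_-$ and $\xi_2=E_2R_+/R_-$. Then $\ord\xi_1=\alpha\nu-1$ and $\ord\xi_2=\beta\nu-1$, and $\cP=0$ reads
\begin{equation}\label{eq_xi}
\kappa_1\xi_1\xi_2+\kappa_2\xi_2+\kappa_3\xi_1+\kappa_4=0 .
\end{equation}
If $0<\nu<1/\beta$, then $\kappa_2\xi_2$ is the only term of least order in \eqref{eq_xi}. So $\nu\le0$ or $\nu\ge1/\beta$.

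Let $\cP_i=E_i\,\partial\cP/\partial E_i$. By \eqref{eq_xi}, $(\kappa_1\xi_1+\kappa_2)(\kappa_1\xi_2+\kappa_3)=-\det K_1$. Hence $\cP_1\ne0$ and
\[
\frac{\cP_2}{\cP_1}=-\frac{\xi_2(\kappa_1\xi_1+\kappa_2)^2}{\xi_1\det K_1}.
\]
Also $K_1\binom{\xi_1}{1}=(\kappa_1\xi_1+\kappa_2)\binom{1}{-\xi_2}$, and $K_1$ preserves the least order of the entries of a vector. Therefore
\[
\ord(\cP_2/\cP_1)=|\ord\xi_2|-|\ord\xi_1|=-(\alpha-\beta)|\nu| .
\]

At the root $X$ we have $\cQ=\omega\cP_1$. Differentiating the identity $\cP(X)=0$ gives $\cP'=(m_1z'/z-X'/X)(\alpha\cP_1+\beta\cP_2)$. Thus
\[
\omega=w\Bigl(m_1\frac{z'}z-\frac{X'}X\Bigr)\Bigl(\alpha+\beta\frac{\cP_2}{\cP_1}\Bigr).
\]
In particular $w\ne0$. The right side has order greater than $-1$ if $\nu=0$, and less than $-1$ otherwise. This contradicts $\ord\omega=-1$.
\end{proof}

Let $\Phi\in\bZ[Z,X_1,\dots,X_n]$ be the norm of $\cP$ from $\bQ(\lambda)$ to $\bQ(z)$, with $z$ written as $Z$. We multiply it by a polynomial in $Z$ of degree $o(d)$ so that its coefficients are coprime integers. Its degree in $Z$ is $o(d)$, and its degree in the $X_j$ is fixed. We fix a prime $p$ greater than the latter degree, and denote reduction modulo $p$ by a hat.

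Put $\varphi(Z)=\Phi(Z,Z^{m_1},\dots,Z^{m_n})$. Apart from $o(d)$ exceptions, the distinct roots of $\varphi$ are values of $z$ at nodes. Let $\cD_p$ be the field of sequences of elements of $\bF_p(Z)$ of degree $o(d)$. As the $\rho_j$ are linearly independent, the substitution $X_j=Z^{m_j}$ is injective on $\cD_p[X^\pm]$.

\begin{lemma}\label{lem_terms}
As a polynomial in $X_1,\dots,X_n$, the reduction $\widehat\Phi$ has at least two terms.
\end{lemma}
\begin{proof}
Give $\bQ(\lambda)$ the absolute value defined by $|\sum f_i\lambda^i|=\max|f_i|_p|q|_p^{i/2}$. It extends the Gauss norm of $\bQ(z)$, and it is invariant under $\lambda\mapsto-\lambda$ and $\lambda\mapsto\bar\lambda$.

The last automorphism permutes the coefficients of $\cP$, up to powers of $z$. It pairs the exponents $0,1$ in case (a), and opposite corners of $\{0,1\}^2$ in case (b). In case (c) it pairs $0$ with $\alpha+\beta$, and $\alpha$ with $\beta$. No exponent is paired with itself, so at least two coefficients of $\cP$ have maximal absolute value. This property passes to the product of $\cP$ with its image under $\lambda\mapsto-\lambda$.
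\end{proof}

In the next lemma, the congruence is modulo $p$ in the ring of integers of $\bC_p$. This is stronger than a congruence modulo the maximal ideal.

\begin{lemma}\label{lem_S}
There is a non-zero $S\in\bF_p[Z]$ of degree $o(d)$ such that $S(z_0)\equiv0\pmod p$ for every root $z_0$ of $\varphi$ which is a $p$-adic unit.
\end{lemma}
\begin{proof}
Let $w\in\bQ$. If $n=1$, take the resultant of $\cP$ and $\cQ-w\cP'$ with respect to $X_1$. If $n=2$, take the resultant with respect to the variable other than $X_j$, for $j=1,2$. Take the norm to $\bQ(z)$ and clear denominators, independently of $w$.

We obtain polynomials $F_{j,w}\in\bQ[Z,X_j]$, of degree $o(d)$ in $Z$ and of bounded degree in $X_j$ and in $w$. By Lemma \ref{lem_coprime}, they are non-zero for all $w\in\bQ$. By \eqref{eq_mult}, every node $\theta$, with $o(d)$ exceptions, is a zero of $F_{j,w}$ for $w=\mult(\theta)/|V|$.

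As $w$ varies, the $F_{j,w}$ span a $\bQ$-space of bounded dimension. The integer polynomials in this space form a lattice of bounded rank. So the primitive integer multiples of the $F_{j,w}$ have only boundedly many reductions modulo $p$. Let $S_j\ne0$ be the product of these reductions. Then $S_j(z_0,z_0^{m_j})\equiv0\pmod p$ for all unit roots $z_0$, with $o(d)$ exceptions. If $n=1$, then $S_1$ is a polynomial in $Z$ alone, and we take $S=S_1$.

If $n=2$, the algebra $\cD_p[X^\pm]/(S_1,S_2)$ has some finite dimension $N$. Given $\varepsilon>0$, choose $u\in\bZ^2$ with $0<u_1\rho_1+u_2\rho_2<\varepsilon$. There is a linear relation among $1,X^u,\dots,X^{Nu}$ in this algebra. Clear denominators and substitute $X_j=Z^{m_j}$. This gives a non-zero polynomial in $Z$, of degree at most $N\varepsilon d+o(d)$, which satisfies the required congruences. So a polynomial $S$ of least degree satisfying them has degree $o(d)$.

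Finally, the exceptional roots are roots of a primitive integer polynomial of degree $o(d)$. We multiply $S$ by its reduction.
\end{proof}

Define $\Delta\in\bZ[Z,X_1,\dots,X_n]$ by
\[
p\Delta=\Phi(Z^p,X_1^p,\dots,X_n^p)-\Phi(Z,X_1,\dots,X_n)^p .
\]
Under $X_j=Z^{m_j}$, it becomes $\delta=(\varphi(Z^p)-\varphi(Z)^p)/p$.

\begin{lemma}\label{lem_div}
The polynomial $\widehat\Phi^{\,p}$ divides $\widehat\Delta$ in $\cD_p[X^\pm]$.
\end{lemma}
\begin{proof}
Let $W$ be the ring of Witt vectors of $\overline\bF_p$. Let $\zeta\in W$ be a root of unity of order prime to $p$ which reduces to a root $\widehat\zeta$ of $\widehat\varphi$, of multiplicity $N$. By Lemma \ref{lem_S}, $\widehat\zeta$ is a root of $S$, say of multiplicity $\sigma\ge1$. Moreover, each of the $N$ roots $z_0$ of $\varphi$ reducing to $\widehat\zeta$ satisfies $(z_0-\zeta)^\sigma\equiv0\pmod p$.

These roots are the roots of a factor $\sum_i f_i(Z-\zeta)^{N-i}\in W[Z]$ of $\varphi$, with $f_0=1$. The valuation of $f_i$ is an integer which is at least $i/\sigma$. So $p^2\mid f_i$ for $i>\sigma$.

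Suppose that $N'=N-\sigma>0$. Then $(Z-\zeta)^{N'}$ divides $\varphi$ modulo $p^2$. Applying the Frobenius automorphism of $W$, we see that $(Z^p-\zeta^p)^{N'}$ divides $\varphi(Z^p)$ modulo $p^2$. Since $Z^p-\zeta^p\equiv(Z-\zeta)^p\pmod p$, both $\varphi(Z^p)$ and $\varphi^p$ are divisible by $(Z-\zeta)^{p(N'-1)}$ modulo $p^2$.

Hence, whatever the sign of $N'$, the polynomial $\widehat\delta$ vanishes at $\widehat\zeta$ to order at least $p(N-2\sigma)$. It follows that
\begin{equation}\label{eq_div}
S^{2p}\,\widehat\delta/\widehat\varphi^{\,p}\in\bF_p[Z^{\pm1}] .
\end{equation}

We may assume $\widehat\Delta\ne0$. Give $X^u$ the weight $\sum u_j\rho_j$, and let $b$ be the highest weight in $\widehat\Delta$ minus the highest weight in $\widehat\Phi^{\,p}$. Divide $\widehat\Delta$ by $\widehat\Phi^{\,p}$, starting from the terms of lowest weight. The weights which arise form a discrete set that is bounded below. After finitely many steps we therefore reach
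\[
\widehat\Delta=\widehat\Phi^{\,p}H+F,
\]
where all weights in $H$ are at most $b$, and either $F=0$ or the lowest weight of $F$ exceeds that of $\widehat\Phi^{\,p}$ by more than $b$.

Substitute $X_j=Z^{m_j}$. By \eqref{eq_div}, the product of $F/\widehat\Phi^{\,p}$ with a polynomial of degree $o(d)$ is a Laurent polynomial of degree at most $bd+o(d)$. If $F\ne0$, its order at $Z=0$ is at least $(b+\gamma)d$, which is impossible. So $F=0$.
\end{proof}

\begin{proposition}\label{prop_one}
None of the cases {\rm(a)}, {\rm(b)}, {\rm(c)} occurs.
\end{proposition}
\begin{proof}
By Lemma \ref{lem_terms}, $\widehat\Phi$ has an irreducible factor $G\in\cD_p[X^\pm]$ involving some $X_j$. Let $N\ge1$ be its multiplicity. Since $p$ exceeds the degree of $\Phi$ in the $X_j$, the multiplicity of $G$ in $\partial_j\widehat\Phi$ is exactly $N-1$. The definition of $\Delta$ gives
\[
\partial_j\widehat\Delta=(\partial_j\widehat\Phi)^p-\widehat\Phi^{\,p-1}\partial_j\widehat\Phi .
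\]
The multiplicities of $G$ in the two terms on the right are $p(N-1)$ and $pN-1$. So $G^{pN}$ does not divide $\partial_j\widehat\Delta$. However, $\partial_j(\widehat\Phi^{\,p})=0$, so Lemma \ref{lem_div} shows that $\widehat\Phi^{\,p}$ divides $\partial_j\widehat\Delta$. This is a contradiction.
\end{proof}

\section{The diameter of a distance-regularized graph}\label{sec_7}

\begin{proof}[Proof of the Main Theorem]
Propositions \ref{prop_two} and \ref{prop_one} show that the sequence of Section \ref{sec_3} does not exist. This proves the theorem for distance-regular graphs.

Let $\Gamma$ be distance-biregular, with $d\ge6$, and let $u$ be the given vertex. The halved graph on the partition class of $u$ is distance-regular \cite{del}, and its diameter is at least $(d-2)/2$. It contains a triangle and is not complete, so its valency is at least three. Its intersection numbers are
\[
\widetilde c_i=\frac{c_{2i-1}(u)\,c_{2i}(u)}{c_2(u)},\qquad
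\widetilde b_i=\frac{b_{2i}(u)\,b_{2i+1}(u)}{c_2(u)} .
\]
After deleting at most $2e+2$ of its columns, at most $r^3$ distinct columns remain. The distance-regular case now applies.
\end{proof}

\begin{corollary}\label{cor}
Let $\Gamma$ be a distance-regularized graph with minimum degree at least three and diameter $d$, and let $u$ be a vertex.
\begin{enumerate}
\item If the intersection array at $u$ contains at most $N$ distinct integers, then $d\le C_{N^3}$.
\item If $\Gamma$ is bipartite and $c_i(u)\le N$ for all but $e$ values of $i$, then $d\le C_{2N+1}(e+1)$.
\item If $\Gamma$ has girth $g$, then $d\le3C_2(2d-g+2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part 1 is the case $e=0$ of the Main Theorem. In a bipartite graph, a column is determined by $c_i(u)$ and the parity of $i$, which gives Part 2.

For Part 3, the columns $1,\dots,\lfloor(g-2)/2\rfloor$ take at most two values. There are at most $(2d-g+5)/2$ other columns, and $2d-g+2\ge1$.
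\end{proof}

It remains open whether the head of a distance-regular graph of valency at least three is bounded by an absolute constant; see \cite{dkt}. By the Main Theorem, along any sequence of such graphs with $h\to\infty$, the number of distinct columns must also tend to infinity. A quantitative form of this statement would be the natural next step.

\begin{problem*}
Find an explicit value of $C_r$. Can $C_r$ be taken to be polynomial in $r$?
\end{problem*}

\end{document}
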